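\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\Sob}{\mathcal{S}_d}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ft}{\mathfrak{t}}
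\newcommand{\sa}{\mathsf{a}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title[Mass Equidistribution over a Number Field]{Mass Equidistribution for Arbitrary Hecke Cusp Forms on $\GL_2$ over a Number Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kowalski, Michel, and VanderKam conjectured that the mass of a newform equidistributes as its level grows. For holomorphic newforms over $\Q$, this is a theorem of Nelson and of Nelson, Pitale, and Saha. We prove the analogous statement over every number field, for arbitrary level, nebentypus, and archimedean type, without assuming the Ramanujan conjecture. More generally, we show that every unit vector in a cuspidal automorphic representation $\pi$ of $\GL_2$ equidistributes at a logarithmic rate in the analytic conductor of $\ad\pi$. The proof combines the Watson--Ichino formula, operator norm bounds for local Whittaker integrals, and a weighted sieve estimate that is valid for sums of any large length.
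\end{abstract}

\maketitle

\section{Introduction}

The square of the absolute value of an $L^2$-normalized automorphic form is a probability density. The mass equidistribution problem asks whether this density becomes uniform as the form becomes more complicated. There are several ways in which a form can become complicated, namely through its eigenvalue, its weight, or its level, and these have mostly been studied one at a time. We first recall what is known on the modular surface, and then turn to the level aspect and to number fields, which are the subject of this paper.

\subsection{Mass Equidistribution on the Modular Surface}

In the eigenvalue aspect, the problem is the arithmetic case of the quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS94}. It was resolved for Hecke--Maa\ss{} cusp forms by Lindenstrauss \cite{Lin06} and Soundararajan \cite{Sou10a}, using the invariance of limit measures under the geodesic flow.

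No such invariance is available for holomorphic forms of large weight. Holowinsky and Soundararajan \cite{HS10} treated these by combining two estimates. Weak subconvexity \cite{Sou10b} together with Watson's formula \cite{Wat08} succeeds unless $L(1,\ad\pi)$ is small, and in that event a sieve bound for shifted convolution sums \cite{Hol10} takes over. Both estimates used the Ramanujan conjecture. Soundararajan and Thorner \cite{ST19} removed it from the first. Very recently, Huang \cite{Hua26}, Thorner \cite{Tho26}, and Zenz \cite{Zen26} independently obtained an unconditional logarithmic rate for Hecke--Maa\ss{} cusp forms of level one. In \cite{Hua26,Zen26}, the role of the Ramanujan conjecture in the sieve is played by an eighth moment bound for Hecke eigenvalues.

\subsection{The Level Aspect and Number Fields}

Kowalski, Michel, and VanderKam \cite{KMV02} conjectured that the mass of a holomorphic newform of growing level equidistributes once it is pushed forward to level one. For trivial nebentypus, this was proven by Nelson \cite{Nel11} for squarefree level and by Nelson, Pitale, and Saha \cite{NPS14} in general; Hu \cite{Hu18} allowed test functions of any fixed level. Huang \cite[Remark 1.5]{Hua26} has announced the analogue for Maa\ss{} newforms over $\Q$ of squarefree level and trivial nebentypus.

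Over other number fields, the method of Holowinsky and Soundararajan has been carried out in the weight aspect. Nelson \cite{Nel12} treated Hilbert modular forms, while Marshall \cite{Mar11} treated cohomological forms over any number field under the Ramanujan conjecture. That conjecture is open for such forms in general, though see \cite{BCGNT} for CM fields. Finally, Nelson \cite{Nel25} has shown that subconvexity for triple product $L$-functions would imply QUE in all aspects at once.

\subsection{Results}

We prove such a general statement unconditionally. Let $F$ be a number field with ad\`ele ring $\A$, and let $\X \coloneqq \PGL_2(F)\backslash\PGL_2(\A)$, with invariant probability measure $dg$. Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2(\A)$, with any central character. To a unit vector $\ph\in\pi$ we attach the probability measure
\[\mu_\ph(\Psi) \coloneqq \int_{\X}\Psi(g)|\ph(g)|^2\,dg.\]

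There is one obstruction to equidistribution. Each Hecke character $\chi$ with $\chi^2=1$ defines a function $\chi\circ\det$ on $\X$, and $\mu_\ph(\chi\circ\det)$ need not vanish if $\pi\otimes\chi\cong\pi$. For $\Psi\in C_c^\infty(\X)$, we therefore put
\[\Psi^{\mathrm{ab}} \coloneqq \sum_{\chi^2=1}\langle\Psi,\chi\circ\det\rangle\,\chi\circ\det,\qquad \Psi^0 \coloneqq \Psi-\Psi^{\mathrm{ab}}.\]
The sum is finite, and $\mu_\ph(\Psi^{\mathrm{ab}})=\int_\X\Psi\,dg$ unless $\pi$ is dihedral with respect to one of the characters occurring in it. We measure $\Psi$ by the Sobolev norm $\Sob$ defined in Section \ref{sec:notation}.

\begin{theorem}\label{thm:main}
There exist $\delta>0$ and $d\ge1$, depending only on $F$, with the following property. Let $\Psi\in C_c^\infty(\X)$ be right-invariant under a compact open subgroup $U$ of $\GL_2(\A_{\mathrm{fin}})$. Then for every $\pi$ and every unit vector $\ph\in\pi$, we have that
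\[\mu_\ph(\Psi)-\mu_\ph(\Psi^{\mathrm{ab}})\ll_{F,U}\Sob(\Psi)\,\bigl(\log(2+C(\ad\pi))\bigr)^{-\delta},\]
where $C(\ad\pi)$ is the analytic conductor of the adjoint lift of $\pi$.
\end{theorem}

In particular, cohomological Hecke cusp forms of large weight equidistribute over every number field, so that the Ramanujan hypothesis of \cite{Mar11} is not needed. The theorem applies equally to oldforms, microlocal lifts, and vectors of arbitrary $K$-type.

We say that a sequence of unit vectors $\ph_j\in\pi_j$ \emph{equidistributes} if $\mu_{\ph_j}(\Psi^0)\to0$ for all $\Psi\in C_c^\infty(\X)$. Twisting $\ph_j$ by a unitary Hecke character changes neither its mass nor $\ad\pi_j$. Our second result allows $C(\ad\pi_j)$ to remain bounded.

\begin{theorem}\label{thm:sequence}
A sequence of unit vectors $\ph_j\in\pi_j$ equidistributes unless some subsequence, after its terms are twisted by unitary Hecke characters, lies in a single representation and has a nonzero weak limit there.
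\end{theorem}

\begin{corollary}\label{cor:KMV}
Over any number field, a sequence of $L^2$-normalized cuspidal newforms equidistributes whenever the norms of their levels tend to infinity. The nebentypus and the archimedean components may vary arbitrarily.
\end{corollary}

When $F$ has odd class number, this says that the mass, pushed forward to $\PGL_2(\oo_F)\backslash(\mathbb{H}^2)^{r_1}\times(\mathbb{H}^3)^{r_2}$, converges to the normalized volume. Theorem \ref{thm:sequence} also has content at level one over $\Q$, where it requires no relation between the weight and the eigenvalue.

\begin{corollary}\label{cor:levelone}
For every orthonormal sequence $(\ph_j)$ of cuspidal Hecke eigenfunctions in $L^2(\SL_2(\Z)\backslash\SL_2(\R))$, the measures $|\ph_j|^2\,dg$ converge weakly to $dg$.
\end{corollary}

\begin{remark}
Our $\delta$ is very small; for weight $0$ forms of level one over $\Q$, Huang \cite{Hua26} obtains $\delta=1/50$. For dihedral $\pi$ we use Siegel's theorem, so that the implied constant is ineffective in that case.
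\end{remark}

\section{Proof Outline}

We follow \cite{HS10} in distinguishing two cases according to the size of $L(1,\ad\pi)$. Write $C$ for the analytic conductor of $\ad\pi$. Since $\ph$ is arbitrary, we have no formula for its Whittaker function, and each step must be arranged so as not to need one.

\begin{itemize}
\item If $L(1,\ad\pi)$ is not small, we expand $\Psi$ spectrally and use weak subconvexity. The saving is a small power of $\log C$, so that we cannot afford to lose even a constant factor at each ramified prime. We write the local integrals in terms of an operator $R_v(s)$ and bound its norm by the Phragm\'en--Lindel\"of principle. This extends the local convexity bound of \cite{NPS14} to all vectors and all places.
\item If $L(1,\ad\pi)$ is small, we unfold against an incomplete Eisenstein series, as in \cite{Hol10}. The Fourier coefficients of $\ph$ may be spread over arbitrarily many ranges of arbitrarily large length, and these ranges interact in a shifted convolution sum. We separate them through the inequality
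\[2|W_nW_{n+h}|\le\frac{\Theta(n+h)}{\Theta(n)}|W_n|^2+\frac{\Theta(n)}{\Theta(n+h)}|W_{n+h}|^2,\]
and construct a single weight $\Theta$ that yields a saving in every range. For ranges of length polynomial in $C$, we control large prime factors by the eighth moment of the Hecke eigenvalues, as in \cite{Hua26,Zen26}. For longer ranges we use Rankin--Selberg theory.
\item It remains to rule out escape of mass. The argument of \cite{Sou10a} uses Hecke operators at small primes, all of which may be ramified here. If some archimedean component of $\pi$ is a principal series, we instead compare $\ph$ high in the cusp with a different vector of $\pi$ at moderate height, where the previous step applies. Otherwise $\pi$ comes from a holomorphic Hilbert modular form, for which the Ramanujan conjecture is known.
\end{itemize}

\section{Preliminaries}

\subsection{Notation}\label{sec:notation}

Let $G \coloneqq \PGL_2$, let $B$ be its upper triangular subgroup, and let $K=\prod_vK_v$ be the standard maximal compact subgroup of $\GL_2(\A)$, with its probability measure. We write
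\[\sn(x) \coloneqq \begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \sa(y) \coloneqq \begin{pmatrix}y&0\\0&1\end{pmatrix},\quad H(\sn(x)\sa(y)k) \coloneqq |y|,\quad \hgt(g) \coloneqq \max_{\gamma\in G(F)}H(\gamma g).\]
We set $\Sob(\Psi) \coloneqq \sum_{\mathcal D}\|\hgt^d\mathcal D\Psi\|_\infty$, where $\mathcal D$ runs over the monomials of degree at most $d$ in a fixed basis of the Lie algebra of $G(F_\infty)$. Let $\psi$ be the standard character of $F\backslash\A$. At a finite place $v$, the residue field has order $q_v$ and $d^\times y$ gives $\oo_v^\times$ volume $1$.

Global $L$-functions do not include archimedean factors. The lift $\ad\pi$ is automorphic, and it is cuspidal unless $\pi$ is dihedral \cite{GJ78}. Let $C_v$ be the analytic conductor of $\ad\pi_v$, and put
\[C \coloneqq 2+\prod_vC_v,\qquad \LL \coloneqq \log C.\]
If $\pi_v$ is tempered, we put $\vartheta_v \coloneqq 0$. Otherwise $\pi_v$ is a unitary twist of $|\cdot|^{-\vartheta_v/2}\boxplus|\cdot|^{\vartheta_v/2}$ with $0<\vartheta_v\le2\theta$, where $\theta \coloneqq 7/64$ \cite{BB11}. For finite $v$, we have that $C_v=1$ if and only if $\pi_v$ is a twist of an unramified representation; in particular, $\vartheta_v=0$ when $C_v>1$. When $C_v=1$, the $\SL_2(\oo_v)$-invariant vectors form a line $\pi_v^\circ$.

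We may assume that $U$ is a principal congruence subgroup. We fix a finite set of places $S_0$ containing the archimedean places, those ramified over $\Q$, those with $U_v\ne K_v$, and those with $q_v$ below a large absolute constant. We enlarge it so that the ring of $S_0$-integers is principal. A place $v$ is \emph{good} if $v\notin S_0$ and $C_v=1$.

Implied constants may depend on $F$ and $U$, and $A$ denotes a constant, depending only on $F$, that may change from line to line. We write $x\lesssim y$ if $x\ll_\e\LL^\e y$ for all $\e>0$.

\subsection{Local Whittaker Integrals}

We realize $\pi_v$ in its Whittaker model, with invariant inner product $\int_{F_v^\times}W(\sa(y))\ol{W'(\sa(y))}\,d^\times y$. A unit vector $W$ gives rise to a probability measure
\begin{equation}\label{eqn:m}
dm_W(y) \coloneqq \int_{K_v}|W(\sa(y)k)|^2\,dk\,d^\times y
\end{equation}
on $F_v^\times$. For $s=\sigma+it$ with $\sigma>\vartheta_v$, we define an operator $R_v(s)$, commuting with $K_v$, by
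\[\langle R_v(s)W,W'\rangle \coloneqq \int_{K_v}\int_{F_v^\times}W(\sa(y)k)\ol{W'(\sa(y)k)}\,|y|^{s-1}\,d^\times y\,dk.\]
For finite $v$, we normalize it by setting
\[J_v(s) \coloneqq \frac{\zeta_v(2s)L(1,\pi_v\times\tilde\pi_v)}{\zeta_v(2)L(s,\pi_v\times\tilde\pi_v)}R_v(s).\]
The following three lemmata are proven in the Appendix.

\begin{lemma}\label{lem:local}
The operators $R_v(s)$ and $J_v(s)$ have the following properties.
\begin{enumerate}
\item For every $v$ and $\vartheta_v+\e\le\sigma\le1$, we have that $\|R_v(\sigma)\|\ll_\e C_v^{-(1-\sigma)/2}$.
\item For $v\notin S_0$ and $0\le\sigma\le1$, we have that $\|J_v(s)\|\le(1+O(q_v^{-1+\vartheta_v}))C_v^{-(1-\sigma)/2}$.
\item For $v$ good and $|\sigma-\frac12|\le\theta$, the operator $J_v(s)$ is the identity on $\pi_v^\circ$ and has norm at most $q_v^{-1/3}$ on its orthogonal complement.
\item For every $v$ and $\frac14<\sigma<1$, the operator $R_v(\sigma)$ is compact.
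\end{enumerate}
\end{lemma}

Let $\Xi_s(g) \coloneqq \int_{K_v}H(kg)^s\,dk$ denote the spherical function. The next identity is a case of \cite[Lemma 3.4.2]{MV10}, extended to nontempered representations.

\begin{lemma}\label{lem:unfold}
For $2\theta<\sigma<1-2\theta$, we have that
\[\int_{G(F_v)}\Xi_s(g)\langle gW,W\rangle\ol{\langle gW',W'\rangle}\,dg=c_v\langle R_v(s)W,W'\rangle\langle R_v(1-s)W',W\rangle.\]
Here $c_v>0$ depends only on the measures, and $c_v=\zeta_v(1)$ if $v\notin S_0$ and $G(\oo_v)$ has volume $1$.
\end{lemma}

\begin{lemma}\label{lem:test}
Let $v$ be archimedean, let $\pi_v$ be a principal or complementary series, and put $Q \coloneqq C_v^{1/2}$. There are absolute constants $c_0,c_1>0$ and a smooth unit vector $W_0\in\pi_v$ such that for $0<x\le c_0$,
\[m_{W_0}\{y:c_1^{-1}xQ\le|y|\le c_1xQ\}\gg x^{1-\vartheta_v}.\]
\end{lemma}

\subsection{Spectral Decomposition}

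We expand $\Psi^0$ in cusp forms and unitary Eisenstein series $\phi$ (see \cite[Section 2]{MV10}), which we take to be normalized, $U$-invariant, $K$-isotypic pure tensors. Writing $d\phi$ for the spectral measure, we have that
\begin{equation}\label{eqn:spectral}
\Psi^0=\int\langle\Psi,\phi\rangle\phi\,d\phi,\qquad\int|\langle\Psi,\phi\rangle|\Lambda_\phi^A\,d\phi\ll\Sob(\Psi).
\end{equation}
Here $\Lambda_\phi\ge1$ is the eigenvalue of $\phi$ under one plus the elliptic Laplacian of $G(F_\infty)$, and $d$ is large in terms of $A$. The constant term of a unitary Eisenstein series is $O(\Lambda_\phi^AH(g)^{1/2})$, so that
\begin{equation}\label{eqn:constant}
\int_{F\backslash\A}\Psi^0(\sn(x)g)\,dx\ll\Sob(\Psi)H(g)^{1/2}.
\end{equation}

Let $T_\pi(\Psi)$ be the operator on $\pi$ for which $\langle T_\pi(\Psi)\ph,\ph'\rangle=\int_\X\Psi^0\ph\ol{\ph'}\,dg$. It commutes with $K_v$ for $v\notin S_0$. It therefore preserves the orthogonal decomposition
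\begin{equation}\label{eqn:decomp}
\pi=\bigoplus_{\ft}\pi_\ft,
\end{equation}
where $\ft$ runs over squarefree products of good primes. The component of $\pi_\ft$ at a good place $v$ is $(\pi_v^\circ)^\perp$ if $v\mid\ft$ and is $\pi_v^\circ$ otherwise; at the remaining places, it is all of $\pi_v$.

\subsection{Incomplete Eisenstein Series}

Fix a smooth function $\kappa\ge0$ that is supported in $[\frac12,4]$ and positive on $[1,2]$. For $Y>0$, let
\[E_Y(g) \coloneqq Y\sum_{\gamma\in B(F)\backslash G(F)}\kappa\left(\frac{H(\gamma g)}{Y}\right).\]
We scale $\kappa$ so that $E_Y$ has mean $1$. For $Y\le1$, we then have that
\begin{equation}\label{eqn:EY}
E_Y(g)-1\ll\min\{1,(Y\hgt(g))^{1/2}\}.
\end{equation}
Indeed, the second bound follows from Mellin inversion and the standard estimate $E(g,\frac12+it)\ll(1+|t|)^A\hgt(g)^{1/2}$. For the first, note that $H(\gamma g)H(\gamma'g)\le1$ for distinct cosets $\gamma,\gamma'$, so that $E_Y(g)=0$ when $Y\hgt(g)>4$.

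\section{Bounds for $L$-Functions}

We begin at the edge of the critical strip, where the argument is the same as that over $\Q$ in \cite[Lemma 2.2]{Hua26} and \cite[Lemma 3.1]{Zen26}. Put $s_0 \coloneqq 1+1/\LL$.

\begin{lemma}\label{lem:edge}
If $\pi$ is not dihedral, then $\LL^{-1}\ll L(s_0,\ad\pi)\ll L(1,\ad\pi)$.
\end{lemma}

\begin{proof}
The logarithm of $\zeta_F(s)L(s,\ad\pi)$ has nonnegative coefficients. This gives the first bound, and also shows that $\frac{L'}{L}(s_0,\ad\pi)\le O(\LL)$. For $1\le\sigma\le s_0$, the Hadamard factorization gives
\[\frac{L'}{L}(\sigma,\ad\pi)=\sum_\rho\Re\frac1{\sigma-\rho}+O(\LL).\]
The standard zero-free region and the absence of Siegel zeros for cusp forms on $\GL_3$ \cite{HR95,Ban97} imply that $|1-\rho|\gg1/\LL$. Each summand is thus at most a constant multiple of its value at $s_0$, and so the sum is $O(\LL)$. We conclude by integrating over $\sigma$.
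\end{proof}

Next, we give the weak subconvex bound of \cite{ST19} over $F$. The deduction is that of Soundararajan and Thorner, which builds on \cite{HB09}.

\begin{lemma}\label{lem:weak}
There exists $\delta_0\in(0,\frac1{10}]$, depending only on $F$, such that for $\pi$ not dihedral and $\pi'$ a unitary cuspidal representation of $\GL_m(\A)$ with $m\le2$,
\[|L(\tfrac12,\ad\pi\times\pi')|^{1/m}\ll C(\pi')^AC^{1/4}\LL^{-3\delta_0}.\]
If $\pi$ is dihedral, the left-hand side is $O(C(\pi')^AC^{1/4}\LL^{-2}L(1,\ad\pi))$.
\end{lemma}

\begin{proof}
Let $\pi$ be nondihedral. The function $L(s) \coloneqq L(s,\ad\pi\times\pi')$ is entire, with analytic conductor $C'\ll C^mC(\pi')^3$. It suffices to show that $\log|L(\frac12)|\le\frac14\log C'-c\log\log C'+O(1)$ for some $c>0$ when $C'$ is large.

For $\sigma\in\{2,4\}$, the nontrivial zeros $\rho=\beta+i\gamma$ satisfy $\sum_\rho\Re(\sigma-\rho)^{-1}=\frac12\log C'+O(1)$. The quantity $3\Re(2-\rho)^{-1}-2\Re(4-\rho)^{-1}$ is at most $3$, and it is negative when $|\gamma|$ exceeds an absolute constant $T_0$. Hence there are $\gg\log C'$ zeros with $|\gamma|\le T_0$.

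By \cite{KS02}, $L(s)$ is a product of standard $L$-functions of unitary cuspidal representations $\Pi$ over $F$ of degree at most $6$. By \cite[Corollary 1.2]{LOT19}, each of these has $O((C(\Pi)T)^{A(1-\sigma)})$ zeros with $\beta>\sigma$ and $|\gamma|\le T$, for $\frac12\le\sigma\le1$ and $T\ge1$. Let $\Delta$ be a small constant multiple of $\log\log C'/\log C'$. Then only $O(\sqrt{\log C'})$ of our zeros have $\beta>1-\Delta$, and by the functional equation the same is true of $\beta<\Delta$.

We now apply the Poisson--Jensen formula in the strip $|\sigma-\frac12|\le w \coloneqq \frac12+1/\log C'$:
\[\log|L(\tfrac12)|\le\sum_\pm\int_\R\frac{\log|L(\frac12\pm w+it)|}{4w\cosh(\pi t/2w)}\,dt-\sum_\rho\log\left|\cot\frac{\pi(\rho-\frac12)}{4w}\right|.\]
The terms of the last sum are nonnegative, and are $\gg\Delta$ if $\Delta\le\beta\le1-\Delta$ and $|\gamma|\le T_0$. This sum is therefore $\gg\log\log C'$. On the right-hand line, we integrate the Dirichlet series for $\log L$ termwise, which multiplies the term indexed by $\nn$ by $1/(2\cosh(w\log\Nm\nn))\le\Nm\nn^{-1/2}$. Since $3\theta<\frac12$, the result is $O(1)$. By the functional equation, the left-hand line then contributes at most $\frac14\log C'+O(1)$, as required.

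If $\pi$ is dihedral, then $\ad\pi$ is an isobaric sum of quadratic characters and at most one dihedral representation of $\GL_2$. For each summand $\Pi$, we have that $L(\frac12,\Pi\times\pi')\ll C(\pi')^AC(\Pi\times\pi')^{1/4-c}$ with $c>0$ absolute \cite[Theorems 1.1 and 1.2]{MV10}. Moreover, $L(1,\ad\pi)\gg_\e C^{-\e}$ by the Brauer--Siegel bound for Hecke $L$-functions.
\end{proof}

\section{Triple Product Computation}

We put $\mathcal E(\pi) \coloneqq \LL^{-2\delta_0}/L(1,\ad\pi)$ if $\pi$ is not dihedral, and $\mathcal E(\pi) \coloneqq \LL^{-1}$ otherwise. For $\phi$ as in \eqref{eqn:spectral}, let $T_\phi$ be the operator on $\pi$ attached to the form $\int_\X\phi\ph\ol{\ph'}\,dg$.

\begin{lemma}\label{lem:triple}
The operator $T_\phi$ is compact, and its norm on $\pi_\ft$ is $O(\Lambda_\phi^A\mathcal E(\pi)\Nm\ft^{-1/3})$.
\end{lemma}

\begin{proof}
The form is a product of local forms, by the uniqueness of trilinear functionals \cite{Pra90,Lok01} if $\phi$ is cuspidal and by unfolding otherwise. The norm of a tensor product of operators is the product of their norms. We may therefore suppose that $\ph=\otimes W_v$ and $\ph'=\otimes W_v'$ are $K$-finite unit pure tensors in $\pi_\ft$.

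Let $\phi=\otimes\phi_v$ lie in a cuspidal representation $\pi'$, and put
\[I_v \coloneqq \int_{G(F_v)}\langle g\phi_v,\phi_v\rangle\langle gW_v,W_v\rangle\ol{\langle gW_v',W_v'\rangle}\,dg.\]
The Watson--Ichino formula \cite[Theorem 1.1]{Ich08} states that
\[\left|\int_\X\phi\ph\ol{\ph'}\,dg\right|^2=c\,\frac{L^{S_0}(\frac12,\pi')L^{S_0}(\frac12,\ad\pi\times\pi')}{L^{S_0}(1,\ad\pi')L^{S_0}(1,\ad\pi)^2}\prod_{v\in S_0}I_v\prod_{v\notin S_0}I_v^*.\]
Here $c$ depends only on $F$ and $S_0$, and $I_v^*$ is $I_v$ divided by $\zeta_v(2)^2$ times the local factor of the displayed ratio. For $v\notin S_0$, we have that $\langle g\phi_v,\phi_v\rangle=\Xi_{s_v}(g)$ with $|\Re s_v-\frac12|\le\theta$, and $L(1,\ad\pi_v')=\zeta_v(1)\zeta_v(2s_v)\zeta_v(2-2s_v)$. Lemma \ref{lem:unfold} thus gives
\[I_v^*=\langle J_v(s_v)W_v,W_v'\rangle\langle J_v(1-s_v)W_v',W_v\rangle.\]
By Lemma \ref{lem:local} (ii) and (iii), we deduce that
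\[\prod_{v\notin S_0}|I_v^*|\le\Nm\ft^{-2/3}\prod_{v\notin S_0,\ C_v>1}(1+O(q_v^{-1}))C_v^{-1/2}\lesssim\Nm\ft^{-2/3}\prod_{v\notin S_0}C_v^{-1/2}.\]
At any place, the standard bound for matrix coefficients \cite[Section 2.5]{MV10} gives $\langle g\phi_v,\phi_v\rangle\ll_v\Lambda_\phi^A\Xi_{5/8}(g)$, as $\theta<\frac18$. The Cauchy--Schwarz inequality and Lemma \ref{lem:unfold} then show that
\begin{equation}\label{eqn:Iv}
I_v\ll_v\Lambda_\phi^A\prod_{W\in\{W_v,W_v'\}}\bigl(\langle R_v(\tfrac58)W,W\rangle\langle R_v(\tfrac38)W,W\rangle\bigr)^{1/2}\ll\Lambda_\phi^AC_v^{-1/2},
\end{equation}
where the product has two factors. We use this for $v\in S_0$. The Euler factors at the finite places of $S_0$ are $\asymp1$, and $L(\frac12,\pi')/L(1,\ad\pi')\ll\Lambda_\phi^A$. The desired bound now follows from Lemma \ref{lem:weak}.

Next, let $\phi$ be the Eisenstein series of a section $\otimes\Phi_v$ induced from a unitary character $\chi$. For $v\notin S_0$, write $\chi_v|\cdot|^{1/2}=|\cdot|^{s_v}$. Rankin--Selberg unfolding expresses the period as
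\[c\,\frac{L^{S_0}(\frac12,\chi)L^{S_0}(\frac12,\ad\pi\otimes\chi)}{L^{S_0}(1,\chi^2)L^{S_0}(1,\ad\pi)}\prod_{v\in S_0}\int_{K_v}\int_{F_v^\times}(\Phi_vW_v\ol{W_v'})(\sa(y)k)\frac{d^\times y}{|y|}\,dk\prod_{v\notin S_0}\langle J_v(s_v)W_v,W_v'\rangle.\]
Since $\Phi_v\ll\Lambda_\phi^AH^{1/2}$, each local integral is
\begin{equation}\label{eqn:IvEis}
\ll\Lambda_\phi^A\langle R_v(\tfrac12)W_v,W_v\rangle^{1/2}\langle R_v(\tfrac12)W_v',W_v'\rangle^{1/2}\ll\Lambda_\phi^AC_v^{-1/4},
\end{equation}
and we conclude as before.

Finally, the restriction of $T_\phi$ to $\pi_\ft$ is a tensor product of finitely many local operators. By \eqref{eqn:Iv}, \eqref{eqn:IvEis}, and Lemma \ref{lem:local} (iv), each of these maps weakly null sequences to sequences tending to zero in norm, and so is compact. As the norms of the restrictions tend to zero with $\Nm\ft$, the operator $T_\phi$ is compact.
\end{proof}

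Inserting this into \eqref{eqn:spectral}, and using dominated convergence for the compactness, we obtain the following.

\begin{theorem}\label{thm:spectral}
The operator $T_\pi(\Psi)$ is compact, and its norm on $\pi_\ft$ is $O(\Sob(\Psi)\mathcal E(\pi)\Nm\ft^{-1/3})$.
\end{theorem}

\section{Sieve Computation}\label{sec:sieve}

In Sections \ref{sec:sieve}--\ref{sec:escape}, we assume that $\pi$ is not dihedral, that $C$ is large, and that
\begin{equation}\label{eqn:hyp}
L(1,\ad\pi)\le\LL^{-\delta_0},\qquad\Nm\ft\le\LL^9.
\end{equation}
Let $S$ consist of the places that are not good together with those dividing $\ft$. Until further notice, ideals are nonzero ideals of the principal ring $\oo_S$ of $S$-integers, and $|\nn|$ denotes the norm of $\nn$. For $u$ in $F_S \coloneqq \prod_{v\in S}F_v$, we put $|u| \coloneqq \prod_{v\in S}|u|_v$; the two notations agree on $\oo_S$. We frequently use the fact that $\sum q_v^{-1}=o(\log\LL)$ over any set of primes with $\prod q_v\le C^{O(1)}$. This applies in particular to the finite places in $S$.

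\subsection{Sums over Primes}

Let $f$ be the multiplicative function with $f(\pp^j) \coloneqq |\lambda(\pp^j)|^2$, where $\lambda(\pp^j)$ are the Hecke eigenvalues of an unramified unitary twist of $\pi_\pp$. The larger Satake parameter has absolute value at most $\min\{|\pp|^\theta,(1+f(\pp))^{1/2}\}$, so that
\begin{equation}\label{eqn:powers}
f(\pp^j)\le(j+1)^2(1+f(\pp))|\pp|^{2\theta(j-1)},\qquad f(\pp)\le4|\pp|^{2\theta}.
\end{equation}
For a Hecke character $\chi$, we have the identity
\begin{equation}\label{eqn:D}
D(s,\chi) \coloneqq \sum_\nn\frac{f(\nn)\chi(\nn)}{|\nn|^s}=\frac{L^S(s,\chi)L^S(s,\ad\pi\otimes\chi)}{L^S(2s,\chi^2)},
\end{equation}
where the Euler factors at primes at which $\chi$ ramifies are omitted. Let $\varrho$ be the residue of $D(s,1)$ at $s=1$, and let $D_\pp \coloneqq \sum_{j\ge0}f(\pp^j)|\pp|^{-j}$. By \eqref{eqn:powers}, both $D_\pp-1$ and $\log D_\pp$ equal $f(\pp)/|\pp|+O(|\pp|^{-3/2})$.

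\begin{lemma}\label{lem:primes}
We have that $\varrho\lesssim L(1,\ad\pi)\lesssim\varrho$. Moreover, for each fixed $A$,
\begin{equation}\label{eqn:primes}
\sum_{|\pp|\le C^A}\frac{(1+f(\pp))^4\log|\pp|}{|\pp|}\ll\LL,\qquad\prod_{|\pp|\le C^A}D_\pp\lesssim\varrho\LL.
\end{equation}
\end{lemma}

\begin{proof}
For $s\ge1$, the Euler factors missing from $D(s,1)$ are $1+O(q_v^{-1})$ when $C_v>1$, and are $1+O(q_v^{-1/2})$ at the remaining $O(\log\LL)$ finite places in $S$. Their product is $\LL^{o(1)}$, which proves the first claim.

By \cite{Kim03}, the representation $\Pi \coloneqq (1\boxplus\ad\pi)\boxtimes(1\boxplus\ad\pi)$ is an isobaric sum of unitary cuspidal representations. Its conductor is $C^{O(1)}$ and its coefficient at $\pp$ is $f(\pp)^2$. The series $-\frac{L'}{L}(s,\Pi\times\tilde\Pi)$ has nonnegative coefficients, and by the Hadamard factorization it is $O(\LL)$ at $s_0$. This gives the first bound in \eqref{eqn:primes}.

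That bound and \eqref{eqn:powers} show that evaluating the Euler factors at $s_0$ instead of at $1$ changes the product in \eqref{eqn:primes} by a bounded factor. The product is thus $\ll D(s_0,1)$, which is $\lesssim\varrho\LL$ by Lemma \ref{lem:edge}.
\end{proof}

\subsection{Sums over Boxes}

Fix a compact set $\Omega_0\subset F_{S_0}^\times$ such that $\Omega_0^{-1}\times\prod_{v\notin S_0}\oo_v^\times$ meets every id\`ele class of norm in $[\frac12,4]$. For $u\in F_S^\times$, let
\[\Omega \coloneqq \Omega_0\times\prod_{v\in S\setminus S_0}\oo_v^\times,\qquad\mathcal B(u) \coloneqq \oo_S\cap u\Omega.\]
Every $n\in\mathcal B(u)$ satisfies $|n|\asymp|u|$. An ideal has $O(1)$ generators in $\mathcal B(u)$, since the ratio of two such generators is an $S_0$-unit in $\Omega_0\Omega_0^{-1}$. By the choice of $\Omega_0$, an ideal $\nn$ with $|u|/|\nn|\in[\frac12,4]$ has at least one.

\begin{lemma}\label{lem:box}
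There is a constant $A_0\ge1$ for which the following statements hold, where $X \coloneqq |u|$.
\begin{enumerate}
\item If $X\ge C^{1/10}$, there exist a function $w\ge1_{\mathcal B(u)}$ on $\oo_S$ and a number $V\asymp X$ such that the sum of $w$ over any residue class modulo $\fd$ equals $V/|\fd|$ whenever $|\fd|\le C^{1/20}$.
\item If $X\ge C^{A_0}$, there exist $w\ge1_{\mathcal B(u)}$ and $V\asymp X$ such that
\[\sum_{\substack{n\ne0,\ \fd_1\mid n\\n\equiv c\ (\fd_2)}}w(n)f(n)=\varrho V\Biggl(\prod_{\pp\mid\fd_1}\left(1-\frac1{D_\pp}\right)\prod_{\pp\mid\fd_2}\frac1{D_\pp(|\pp|-1)}+O\left(\frac1C\right)\Biggr)\]
whenever $\fd_1\fd_2$ is squarefree of norm at most $C^{1/20}$ and $c$ is invertible modulo $\fd_2$.
\item The sum of $f$ over $\mathcal B(u)$ is $\lesssim\varrho\LL X$ for all $u$, and is $\ll\varrho X$ if $X\ge C^{A_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we take $w(n) \coloneqq w_0(n/u)$. Here $w_0$ is the product of the functions $1_{\oo_v}$ for $v\in S\setminus S_0$ with a fixed Schwartz function on $F_{S_0}$ that majorizes $1_{\Omega_0}$ and has compactly supported Fourier transform. A nonzero element $\xi$ of the lattice dual to $\fd\subset F_S$ satisfies $|u\xi|\ge X/|\fd|$. Thus only the zero frequency survives in the Poisson summation formula.

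For (ii), we instead take $w_0$ to be the product of the functions $1_{\oo_v^\times}$ for $v\in S\setminus S_0$ with a fixed majorant in $C_c^\infty(F_{S_0}^\times)$ that is invariant under units at the finite places. The sum in question is then the sum over $F^\times$ of a factorizable function on $\A^\times$, to which we apply Mellin inversion on $F^\times\backslash\A^\times$. Only characters $\chi$ of conductor dividing $\fd_2$ occur, with weights that decay rapidly in their archimedean parameters. The Mellin transform outside $S$ is \eqref{eqn:D}, modified at the primes dividing $\fd_1\fd_2$.

We move the contour to $\Re s=\frac34$. Since $\ad\pi$ is cuspidal, the only pole is at $\chi|\cdot|^s=|\cdot|$. There the Euler factor $D_\pp$ is replaced by $D_\pp-1$ for $\pp\mid\fd_1$ and by $1/(|\pp|-1)$ for $\pp\mid\fd_2$, which gives the main term. The remaining integral is $O(C^AX^{3/4})$ by the convexity bound. This is acceptable for large $A_0$, as $\varrho\ge\LL^{-2}$.

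Part (iii) follows from (ii) if $X\ge C^{A_0}$, and from the second bound in \eqref{eqn:primes} otherwise.
\end{proof}

Put $\ell \coloneqq (\log\LL)^{5/4}$ and $z \coloneqq C^{1/\ell}$. Let $\QQ$ be the set of primes of $\oo_S$ of norm at most $z$. We call an element or an ideal \emph{smooth} if all of its prime factors lie in $\QQ$, and \emph{rough} if none of them do. By Mertens' theorem and Lemma \ref{lem:primes},
\begin{equation}\label{eqn:DQ}
\sum_{\pp\in\QQ}\frac1{|\pp|}=(1+o(1))\log\LL,\qquad D_\QQ \coloneqq \prod_{\pp\in\QQ}D_\pp\lesssim\varrho\LL\lesssim\LL^{1-\delta_0}.
\end{equation}

\begin{lemma}\label{lem:brun}
Let $a,h\in\oo_S$ be nonzero and of norm at most $C$, and let $t_\pp\in[0,1]$ for $\pp\in\QQ$. Put
\[t(n) \coloneqq \prod_{\pp\in\QQ,\ \pp\mid n}t_\pp,\qquad\bar t \coloneqq \exp\Biggl(-\sum_{\pp\in\QQ}\frac{1-t_\pp}{|\pp|}\Biggr).\]
With $b$ running over the rough elements of $\mathcal B(u)$, we have that
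\[\sum_bt(ab+h)\lesssim\frac{|u|}{\LL}\,\bar t\quad\text{if $|u|\ge C^{1/10}$},\qquad\sum_bf(b)t(ab+h)\lesssim\frac{\varrho|u|}{D_\QQ}\,\bar t\quad\text{if $|u|\ge C^{A_0}$}.\]
\end{lemma}

\begin{proof}
We use Brun's pure sieve. Replacing $t_\pp$ by $1$ for $\pp\mid ah$ increases the sums and changes $\bar t$ by a factor $\LL^{o(1)}$. Having done so, we put
\[x_\pp(b) \coloneqq 1_{\pp\mid b}+(1-t_\pp)1_{\pp\mid ab+h}\in[0,1].\]
The product $\prod_{\pp\in\QQ}(1-x_\pp(b))$ equals $t(ab+h)$ if $b$ is rough and vanishes otherwise. Let $j_0\sim100\log\LL$ be even. By the Bonferroni inequalities, this product is at most $\sum_{j\le j_0}(-1)^je_j(x(b))$, where $e_j$ is the $j$-th elementary symmetric polynomial. Only $C^{o(1)}$ moduli occur, each of norm at most $z^{j_0}=C^{o(1)}$.

We sum against $w$ as in Lemma \ref{lem:box} (i), or against $wf$ as in Lemma \ref{lem:box} (ii). Up to the factor $V$ or $\varrho V$ and an error $O(C^{-1/2})$, this replaces $x_\pp$ by $\gamma_\pp\in[0,1]$, where in the two cases
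\[1-\gamma_\pp=1-\frac{2-t_\pp}{|\pp|},\qquad1-\gamma_\pp=\frac1{D_\pp}\left(1-\frac{1-t_\pp}{|\pp|-1}\right).\]
The resulting alternating sum is at most $\prod(1-\gamma_\pp)+e_{j_0}(\gamma)$. By \eqref{eqn:DQ}, we have that $\sum\gamma_\pp\le3\log\LL$, and hence $e_{j_0}(\gamma)\le(3\log\LL)^{j_0}/j_0!\le\LL^{-100}$. This is negligible, as $\bar t/\LL$ and $\bar t/D_\QQ$ exceed $\LL^{-3}$. The products give the stated bounds.
\end{proof}

\subsection{The Weighted Sum}

Put $\eta \coloneqq \delta_0/3$, $\xi \coloneqq \eta/3$, and $\tau \coloneqq 1+\xi$. Let $\PP$ be the set of $\pp\in\QQ$ with $f(\pp)\le1-\eta$, and let $\Sigma \coloneqq \sum_{\pp\in\PP}|\pp|^{-1}$. From \eqref{eqn:DQ},
\[(\delta_0-o(1))\log\LL\le\sum_{\pp\in\QQ}\frac{1-f(\pp)}{|\pp|}\le\Sigma+(\eta+o(1))\log\LL,\]
so that $\Sigma\ge\eta\log\LL$. For nonzero $n\in\oo_S$, let $\omega(n)$ be the number of primes in $\PP$ that divide $n$. Let $P(n)$ be the largest norm of a prime in $\QQ$ that divides $n$, with $P(n) \coloneqq 2$ if there is none. We define
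\[r(n) \coloneqq \frac{\LL}{\log P(n)}\in[1,2\LL],\qquad\Theta(n) \coloneqq r(n)^{7/12}\tau^{-\omega(n)}.\]
The factor $\tau^{-\omega(n)}$ produces the saving. The factor $r(n)^{7/12}$ compensates for the possibility that $f$ is unusually large on rough ideals of a few particular sizes.

\begin{theorem}\label{thm:sieve}
Let $\delta_1 \coloneqq \eta^3/7$. For $|u|\ge C^{1/5}$ and nonzero $h\in\oo_S$ with $|h|\le C$, we have that
\[\sum_{\substack{n\in\mathcal B(u)\\n\ne-h}}f(n)\frac{\Theta(n+h)}{\Theta(n)}\ll\varrho|u|\LL^{-\delta_1}.\]
\end{theorem}

\begin{proof}
Write $n=ab$, where $a$ runs over a set of generators of the smooth ideals and $b\in\mathcal B(u/a)$ is rough. With $f_\tau(a) \coloneqq f(a)\tau^{\omega(a)}$, the sum is
\begin{equation}\label{eqn:ab}
\sum_af_\tau(a)r(a)^{-7/12}\sum_bf(b)\Theta(ab+h).
\end{equation}
Comparing Euler products, we have that
\begin{equation}\label{eqn:ftau}
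D_\tau \coloneqq \sum_a\frac{f_\tau(a)}{|a|}\ll D_\QQ e^{\xi(1-\eta)\Sigma}.
\end{equation}

\emph{Large smooth parts.} By Rankin's trick, \eqref{eqn:powers}, and \eqref{eqn:DQ},
\[\sum_{|a|>C^{1/10}}\frac{f_\tau(a)}{|a|}\le e^{-\ell/10}\sum_a\frac{f_\tau(a)}{|a|^{1-1/\log z}}\ll e^{-\ell/10}\LL^{O(1)}.\]
Since $\Theta\ll\LL$, Lemma \ref{lem:box} (iii) shows that these $a$ contribute $O(\varrho|u|/\LL)$ to \eqref{eqn:ab}. We henceforth assume that $|a|\le C^{1/10}$.

\emph{A moment of $\Theta$.} Let $M\le2\LL$ run over the powers of $2$. Put $t_\pp \coloneqq 0$ if $|\pp|>C^{1/M}$; for the other primes of $\QQ$, put $t_\pp \coloneqq \tau^{-3/2}$ if $\pp\in\PP$ and $t_\pp \coloneqq 1$ otherwise. If $M\le r(n)<2M$, then $\Theta(n)^{3/2}\ll M^{7/8}t(n)$. Moreover,
\[1-t_\pp\ge(1-\tau^{-3/2})1_{\pp\in\PP}+\tau^{-3/2}1_{|\pp|>C^{1/M}}.\]
The sum of $|\pp|^{-1}$ over $\pp\in\QQ$ with $|\pp|>C^{1/M}$ is at least $\log M-o(\log\LL)$. As $\tau^{-3/2}\ge\frac78$, we find that $M^{7/8}\bar t\lesssim\Upsilon \coloneqq \exp(-(1-\tau^{-3/2})\Sigma)$. Summing over $M$, we deduce that both bounds in Lemma \ref{lem:brun} hold with $t$ replaced by $\Theta^{3/2}$ and $\bar t$ replaced by $\Upsilon$. Since $\frac23(1-\tau^{-3/2})\ge\xi-\frac54\xi^2$, the bound \eqref{eqn:ftau} gives
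\begin{equation}\label{eqn:gain}
D_\tau\Upsilon^{2/3}\ll D_\QQ\exp\left(\left(\tfrac54\xi^2-\xi\eta\right)\Sigma\right)\le D_\QQ\LL^{-\eta^3/6}.
\end{equation}

\emph{Long sums.} Suppose that $|u|\ge C^{A_0+1}$. By H\"older's inequality and the second bound in Lemma \ref{lem:brun},
\[\sum_bf(b)\Theta(ab+h)\le\Bigl(\sum_bf(b)\Bigr)^{1/3}\Bigl(\sum_bf(b)\Theta(ab+h)^{3/2}\Bigr)^{2/3}\lesssim\frac{\varrho|u|}{D_\QQ|a|}\Upsilon^{2/3}.\]
The theorem follows in this case from \eqref{eqn:gain}.

\emph{Sums of polynomial length.} Suppose that $|u|<C^{A_0+1}$. As in \cite{Hua26}, we interpolate below the eighth moment. By \eqref{eqn:primes} and H\"older's inequality,
\[\sum_{z<|\pp|\le C^{A_0+2}}\frac{(1+f(\pp))^3}{|\pp|}\ll\ell^{3/4}(\log\ell)^{1/4}=o(\log\LL).\]
As $6\theta<1$, it follows from \eqref{eqn:powers} that
\begin{equation}\label{eqn:rough}
\sum_{\mathfrak b\text{ rough},\ |\mathfrak b|\le C^{A_0+2}}\frac{f(\mathfrak b)^3}{|\mathfrak b|}\lesssim1.
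\end{equation}
Let $\beta(X)$ be the part of this sum with $c^{-1}X\le|\mathfrak b|\le cX$, where $c$ is a large constant. By H\"older's inequality and the first bound in Lemma \ref{lem:brun},
\[\sum_bf(b)\Theta(ab+h)\le\Bigl(\sum_bf(b)^3\Bigr)^{1/3}\Bigl(\sum_b\Theta(ab+h)^{3/2}\Bigr)^{2/3}\lesssim\frac{|u|}{|a|}\,\beta\left(\frac{|u|}{|a|}\right)^{1/3}\frac{\Upsilon^{2/3}}{\LL^{2/3}}.\]
In view of \eqref{eqn:gain} and the bound $D_\QQ\lesssim\varrho\LL$, it suffices to prove that
\begin{equation}\label{eqn:claim}
\sum_a\frac{f_\tau(a)}{|a|\,r(a)^{7/12}}\,\beta\left(\frac{|u|}{|a|}\right)^{1/3}\lesssim D_\tau\LL^{-1/3}.
\end{equation}

The unit ideal contributes $\lesssim\LL^{-7/12}$. Any other $a$ with $M\le r(a)<2M$ generates an ideal $\mathfrak a\pp^j$ with $j\ge1$, $\pp\nmid\mathfrak a$, and $C^{1/(2M)}<|\pp|\le C^{1/M}$. By \eqref{eqn:powers}, we have that $f_\tau(\pp^j)|\pp|^{-j}\ll2^{-j/2}(1+f(\pp))/|\pp|$. We fix $\mathfrak a$ and $j$, put $X \coloneqq |u|/|\mathfrak a|$, and sum over $\pp$ in this range:
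\[\sum_\pp\frac{1+f(\pp)}{|\pp|}\beta\left(\frac X{|\pp|^j}\right)^{1/3}\le\Biggl(\sum_\pp\frac{(1+f(\pp))^4}{|\pp|}\Biggr)^{1/4}\Biggl(\sum_\pp\frac{\beta(X/|\pp|^j)}{|\pp|}\Biggr)^{1/3}\Biggl(\sum_\pp\frac1{|\pp|}\Biggr)^{5/12}.\]
The first sum on the right is $O(M)$ by \eqref{eqn:primes}, and the third is $O(1)$. In the second, a given $\mathfrak b$ confines $|\pp|$ to an interval whose endpoints have bounded ratio. On such an interval, $\sum|\pp|^{-1}\ll M/\LL$ by Chebyshev's bound. The second sum is therefore $\lesssim M/\LL$ by \eqref{eqn:rough}, and the right-hand side is $\lesssim M^{7/12}\LL^{-1/3}$. Summing over $\mathfrak a$, $j$, and $M$ yields \eqref{eqn:claim}.
\end{proof}

\section{Fourier Coefficient Computation}

Let $\mathcal V \coloneqq \bigotimes_{v\in S}\pi_v\otimes\bigotimes_{v\notin S}\pi_v^\circ$, which contains $\pi_\ft$. Let $\ph\in\mathcal V$ be a smooth unit vector, not necessarily a pure tensor, with expansion $\ph(g)=\sum_{n\in F^\times}W(\sa(n)g)$. Its component at $S$ defines a probability measure $m$ on $F_S^\times$ as in \eqref{eqn:m}. For $y=(y_S,y^S)\in\A^\times$, we have that
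\begin{equation}\label{eqn:W}
\int_K|W(\sa(y)k)|^2\,dk\,d^\times y=\frac{c_F}{\varrho}f(y^S)|y^S|\,dm(y_S)\,d^\times y^S,
\end{equation}
where $f(y^S)$ is the value of $f$ at the ideal of $y^S$ and vanishes if this is not integral. The constant $c_F$ depends only on $F$, as one sees by unfolding $\int_\X E(g,s)|\ph(g)|^2\,dg$ and taking the residue at $s=1$.

By Lemma \ref{lem:local} (i), we have that $\int|u|^{-1/2}\,dm(u)\le\prod_{v\in S}\|R_v(\frac12)\|\le C^{-1/4+o(1)}$, and hence
\begin{equation}\label{eqn:small}
m\{u:|u|\le C^{1/4}\}\ll C^{-1/9}.
\end{equation}

\begin{theorem}\label{thm:fourier}
For $\ph\in\mathcal V$ a smooth unit vector and $\LL^{-1}\le Y\le1$, we have that
\[\mu_\ph(\Psi^0E_Y)\ll\Sob(\Psi)\bigl(Y^{1/2}+Y^{-1}\LL^{-\delta_1}\bigr).\]
\end{theorem}

\begin{proof}
Write $\Psi^0(\sn(x)g)=\sum_{h\in F}\Psi_h(g)\psi(hx)$. Unfolding $E_Y$, we find that $\mu_\ph(\Psi^0E_Y)$ is a constant multiple of
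\[\sum_{h\in F}\int_{F^\times\backslash\A^\times}\frac Y{|y|}\kappa\left(\frac{|y|}Y\right)\int_K\Psi_h(\sa(y)k)\sum_{n\ne0,-h}W(\sa(ny)k)\ol{W(\sa((n+h)y)k)}\,dk\,d^\times y.\]
Let $N \coloneqq [F:\Q]$, and let $y_0$ be the id\`ele equal to $Y^{1/N}$ at the archimedean places and to $1$ elsewhere. We may take $y$ in the set $y_0\Omega^{-1}\times\prod_{v\notin S}\oo_v^\times$. Let $M_h$ be the supremum of $|\Psi_h(\sa(y)k)|$ over such $y$ and over $k\in K$. By the Cauchy--Schwarz inequality and \eqref{eqn:EY}, the term indexed by $h$ is $\ll M_h\mu_\ph(E_Y)\ll M_h$.

By \eqref{eqn:constant}, we have that $M_0\ll\Sob(\Psi)Y^{1/2}$. The $U$-invariance of $\Psi$ forces $M_h=0$ unless $h$ lies in a fixed fractional ideal of $\oo_F$ contained in $\oo_{S_0}$. Integration by parts gives $M_h\ll\Sob(\Psi)(1+Y^{1/N}\|h\|)^{-N-1}$, where $\|\cdot\|$ is a norm on $F_\infty$. Consequently, $\sum_hM_h\ll\Sob(\Psi)/Y$. As $|h|\ll\|h\|^N$, the terms with $|h|>C$ contribute only $O(\Sob(\Psi)C^{-1/(2N)})$.

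Let $0<|h|\le C$. Only $n\in\oo_S$ contribute, and we apply the weighted inequality from Section 2 to each summand. By \eqref{eqn:W}, the integral of $|W(\sa(ny)k)|^2$ over $k$ and over our set of $y$ is
\[\frac{c_F}{\varrho}\frac{f(n)}{|n|}\,m\{u:n\in\mathcal B(u/y_0)\}.\]
The term indexed by $h$ is therefore
\[\ll M_h\sum_\pm\int\frac1{\varrho|u/y_0|}\sum_{\substack{n\in\mathcal B(u/y_0)\\n\ne\mp h}}f(n)\frac{\Theta(n\pm h)}{\Theta(n)}\,dm(u).\]
For $|u|>C^{1/4}$, the integrand is $O(\LL^{-\delta_1})$ by Theorem \ref{thm:sieve}. For the remaining $u$, it is $\ll\varrho^{-1}\LL\prod_{|\pp|\le C}D_\pp^2\ll\LL^{O(1)}$, and we use \eqref{eqn:small}. Thus the term is $O(M_h\LL^{-\delta_1})$, which yields the result.
\end{proof}

We henceforth put $Y_0 \coloneqq \LL^{-2\delta_1/3}$ and $Z_0 \coloneqq \LL^{\delta_1/(3d+3)}$. At $Y=Y_0$, the bound in Theorem \ref{thm:fourier} is $O(\Sob(\Psi)Y_0^{1/2})$.

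\begin{corollary}\label{cor:moderate}
For every smooth unit vector $\ph\in\mathcal V$ and $0<Z\ll Z_0$, we have that $\mu_\ph(E_Z)\ll1$.
\end{corollary}

\begin{proof}
For $Z\le1$, this follows from \eqref{eqn:EY}. For $Z>1$, the function $\Psi \coloneqq E_Z-E_1$ is $K$-invariant and compactly supported. It satisfies $\Sob(\Psi)\ll Z^{d+1}$, and unfolding shows that $\Psi^{\mathrm{ab}}=0$. By \eqref{eqn:EY}, we have that $\Psi=\Psi E_{Y_0}+O(\Sob(\Psi)Y_0^{1/2})$. Theorem \ref{thm:fourier} thus gives $\mu_\ph(\Psi)\ll Z^{d+1}Y_0^{1/2}\ll1$.
\end{proof}

\section{Ruling Out Escape of Mass}\label{sec:escape}

Unfolding $E_Z$ and using \eqref{eqn:W}, we find that for some $c>0$ depending only on $F$,
\begin{equation}\label{eqn:massA}
\mu_\ph(E_Z)=\int\Av\left(\frac{|u|}Z\right)dm(u),\qquad\Av(x) \coloneqq \frac c{\varrho x}\sum_\nn f(\nn)\kappa\left(\frac x{|\nn|}\right).
\end{equation}
Lemma \ref{lem:box} (iii) shows that $\Av(x)\le\LL^2$ for all $x$, and hence that $\mu_\ph(E_Z)\le\LL^2$ for all $Z$.

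\begin{lemma}\label{lem:high}
For every smooth unit vector $\ph\in\mathcal V$ and $1\le Z\le\LL^3$, we have that $\mu_\ph(E_Z)\lesssim1+Z/Z_0$.
\end{lemma}

\begin{proof}
Suppose first that every archimedean component of $\pi$ is a discrete series. Then $F$ is totally real and $\ad\pi$ is regular algebraic, self-dual, and cuspidal. Such a representation is tempered at its unramified places \cite{Clo13}, so that $f(\pp^j)\le(j+1)^2$. Writing $\log|\nn|=\sum_{\pp^j\|\nn}\log|\pp^j|$ and using Chebyshev's bound, we obtain
\[\sum_{|\nn|\le2x}f(\nn)\log|\nn|\ll x\prod_{|\pp|\le2x}D_\pp.\]
By \eqref{eqn:primes}, it follows that $\Av(x)\lesssim1$ for $C^{1/10}\le x\le C^{A_0}$. The same holds for larger $x$ by Lemma \ref{lem:box} (iii). Together with \eqref{eqn:small} and \eqref{eqn:massA}, this gives $\mu_\ph(E_Z)\lesssim1$.

Otherwise, Lemma \ref{lem:test} applies at some archimedean place $v$; let $Q$ and $W_0$ be as in that lemma. Write $\mathcal V=\pi_v\otimes\mathcal V'$. Each smooth unit vector $\ph'\in\mathcal V'$ defines a probability measure $m'$ on $F_{S\setminus\{v\}}^\times$. For any $Z>0$, we put
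\[\alpha(Z) \coloneqq \sup_{\ph'}\int\Av\left(\frac{Q|u'|}Z\right)dm'(u').\]
Since $\kappa$ is positive on $[1,2]$, we have that $\Av(x_1)\ll\sum_{j=O(1)}\Av(2^jx_2)$ whenever $x_1\asymp x_2$. Take $x \coloneqq c_0\min\{1,Z_0/Z\}$. Lemma \ref{lem:test}, followed by \eqref{eqn:massA} and Corollary \ref{cor:moderate} for the vector $W_0\otimes\ph'$, gives
\[x^{1-\vartheta_v}\int\Av\left(\frac{Q|u'|}Z\right)dm'(u')\ll\sum_{j=O(1)}\mu_{W_0\otimes\ph'}(E_{2^jxZ})\ll1.\]
Thus $\alpha(Z)\ll(1+Z/Z_0)^{1-\vartheta_v}$. Interpolating with the bound $\alpha(Z)\le\LL^2$, we obtain
\[\alpha(Z)\ll\LL^{4\e}\left(1+\frac Z{Z_0}\right)^\gamma,\qquad\gamma \coloneqq (1-\vartheta_v)(1-2\e)\le1-\vartheta_v-\e.\]

Now let $\ph\in\mathcal V$ be arbitrary, and let $m_v$ be the marginal of $m$ on $F_v^\times$. Fixing the $v$-component of the argument of the Whittaker function of $\ph$ produces a vector in $\mathcal V'$. Hence, by \eqref{eqn:massA},
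\[\mu_\ph(E_Z)\le\int\alpha\left(\frac{QZ}{|y|}\right)dm_v(y)\ll\LL^{4\e}\left(1+\left(\frac{QZ}{Z_0}\right)^\gamma\|R_v(1-\gamma)\|\right).\]
The last norm is $O_\e(Q^{-\gamma})$ by Lemma \ref{lem:local} (i), which completes the proof.
\end{proof}

\begin{theorem}\label{thm:escape}
For every smooth unit vector $\ph\in\mathcal V$ and $Z\ge1$, we have that
\[\mu_\ph\{g:\hgt(g)\ge Z\}\lesssim Z^{-1}+Z_0^{-1}.\]
\end{theorem}

\begin{proof}
The left-hand side is $\ll\sum_{j\ge0}\mu_\ph(E_{2^jZ})/(2^jZ)$. We apply Lemma \ref{lem:high} to the $O(\log\LL)$ terms with $2^jZ\le\LL^3$, and the bound $\mu_\ph(E_{2^jZ})\le\LL^2$ to the others.
\end{proof}

\section{Putting Everything Together}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $C$ is large. Since $T_\pi(\Psi)$ is bounded and preserves \eqref{eqn:decomp}, we may also assume that $\ph$ is a smooth unit vector in some $\pi_\ft$. Theorem \ref{thm:spectral} and Lemma \ref{lem:edge} give $\mu_\ph(\Psi^0)\ll\Sob(\Psi)\LL^{-\delta_0}$ if $\pi$ is dihedral or if either condition in \eqref{eqn:hyp} fails.

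In the remaining case, we write
\[\mu_\ph(\Psi^0)=\mu_\ph(\Psi^0E_{Y_0})+O\bigl(\|\Psi\|_\infty\,\mu_\ph(|E_{Y_0}-1|)\bigr).\]
The first term is $O(\Sob(\Psi)Y_0^{1/2})$ by Theorem \ref{thm:fourier}. By \eqref{eqn:EY} and Theorem \ref{thm:escape},
\[\mu_\ph(|E_{Y_0}-1|)\ll Y_0^{1/4}+\mu_\ph\{g:\hgt(g)\ge Y_0^{-1/2}\}\lesssim Y_0^{1/4}+Z_0^{-1}.\]
The theorem follows with $\delta=\delta_1/(3d+4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sequence}]
Suppose that $|\mu_{\ph_j}(\Psi^0)|$ is bounded away from zero along a subsequence. By Theorem \ref{thm:main}, the conductors $C(\ad\pi_j)$ are bounded along it, so that $\ad\pi_j$ takes only finitely many values. Two cuspidal representations with the same adjoint lift are twists of each other \cite[Theorem 4.1.2]{Ram00}. After twisting and passing to a further subsequence, we may therefore assume that the $\ph_j$ lie in a single $\pi$ and converge weakly. If the limit were zero, then $\langle T_\pi(\Psi)\ph_j,\ph_j\rangle$ would tend to zero, since $T_\pi(\Psi)$ is compact by Theorem \ref{thm:spectral}.
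\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:KMV} and \ref{cor:levelone}]
Suppose that $\ph_j\cdot(\chi_j\circ\det)$ lies in a fixed $\pi$ along a subsequence. We must show that these vectors tend weakly to zero.

In Corollary \ref{cor:KMV}, the conductors of the $\chi_j$ tend to infinity, since the levels do. A newform is invariant under $\sa(\prod_v\oo_v^\times)$, so that its twist transforms under this group by $\chi_j$. Each character of this group occurs only finitely often, and distinct characters give orthogonal vectors.

In Corollary \ref{cor:levelone}, each $\ph_j$ lies in an irreducible representation by strong multiplicity one. The characters $\chi_i/\chi_j$ are quadratic and unramified at every prime, and hence trivial. The twisted sequence is therefore still orthonormal.
\end{proof}

\begin{remark}
Sections \ref{sec:sieve}--\ref{sec:escape} rely on the Fourier expansion at a cusp. Our argument consequently does not apply to compact quotients attached to quaternion division algebras.
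\end{remark}

\appendix

\section{Local Computations}

We fix a place $v$, which we mostly omit from the notation, and we write $L(s) \coloneqq L(s,\pi_v\times\tilde\pi_v)$. Replacing $\psi(x)$ by $\psi(cx)$ multiplies $R(s)$ by $|c|^{1-s}$. We may therefore suppose that $\psi$ is unramified when $v$ is finite.

\subsection{Operator Norm Bounds}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Let $W,W'$ be $K$-finite unit vectors, and put $R^*(s) \coloneqq \langle R(s)W,W'\rangle$. The Cauchy--Schwarz inequality gives $|R^*(s)|\le1$ for $\sigma=1$. Up to a constant, $\zeta_v(2s)R^*(s)$ is the local Rankin--Selberg integral of $W$ and $\ol{W'}$ against the standard self-dual Schwartz function on $F_v^2$. By \cite{Jac72}, the quotient $\zeta_v(2s)R^*(s)/L(s)$ is a Laurent polynomial in $q^s$ if $v$ is finite, and a polynomial times an exponential otherwise. It satisfies the functional equation
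\begin{equation}\label{eqn:FE}
\frac{\zeta_v(2-2s)R^*(1-s)}{L(1-s)}=\pm\epsilon(s,\pi_v\times\tilde\pi_v,\psi)\frac{\zeta_v(2s)R^*(s)}{L(s)}.
\end{equation}
The epsilon factor has absolute value $C_v^{1/2-\sigma}$ if $v$ is finite, and $1$ otherwise.

Let $v$ be finite. Then $\langle J(s)W,W'\rangle$ is bounded by $1+O(q^{-1+\vartheta})$ for $\sigma=1$, and by $C_v^{-1/2}$ times this for $\sigma=0$. The three lines theorem gives (ii), and hence (i).

Let $v$ be archimedean, and write $L(s)=\prod_j\Gamma_\R(s+\mu_j)$. The multiset of the $\mu_j$ is stable under conjugation, $\Re\mu_j\ge-\vartheta$, and $\prod_j(1+|\mu_j|)\asymp C_v$. The function
\[e^{s^2}R^*(s)\prod_j\frac{s+\mu_j}{s+\mu_j+2}\]
is holomorphic and bounded for $0\le\sigma\le1$, and it is $O(1)$ for $\sigma=1$. Stirling's formula shows that
\[\frac{w}{w+2}\frac{\Gamma_\R(w)}{\Gamma_\R(1+\ol w)}\ll(1+|w|)^{-1/2}\qquad\text{for $\Re w\ge-\tfrac14$}.\]
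Applying this with $w=it+\mu_j$ in \eqref{eqn:FE}, we see that our function is $O(C_v^{-1/2})$ for $\sigma=0$; the factor $e^{s^2}$ absorbs the polynomial dependence on $t$. The three lines theorem gives (i), as the product over $j$ is $\gg_\e1$ at $s=\sigma\ge\vartheta+\e$.

We turn to (iii). The assertion about $\pi_v^\circ$ is the unramified Rankin--Selberg identity. Suppose that $W,W'\perp\pi_v^\circ$, and write
\[R^*(s)=\sum_{j\in\Z}m_jq^{j(s-1)},\qquad\langle J(s)W,W'\rangle=\sum_{j\in\Z}a_jq^{j(s-1)},\]
where $m_j$ is the contribution from $|y|=q^j$. Since $\sum|m_j|\le1$, we have that $\sum|a_j|\ll1$ and $a_0=m_0+O(q^{-1+2\theta})$. From \eqref{eqn:FE}, we have that $|a_{-j}|=q^{-j}|a_j|$. For $|\sigma-\frac12|\le\theta$, it follows that
\[\langle J(s)W,W'\rangle\ll|m_0|+q^{-1/2+\theta}.\]
As $\frac12-\theta>\frac13$ and $q$ is large, it suffices to show that $|m_0|\le1/q$.

Let $P$ be the operator that averages over $\sn(\oo)$. It multiplies $W(\sa(y))$ by $1_{|y|\le1}$. Hence $|m_0|$ is at most the norm of $\int_Kk^{-1}Pk\,dk$ on $(\pi_v^\circ)^\perp$. This operator is a scalar on each $K$-type, and $(\pi_v^\circ)^\perp$ is, up to a twist, the representation of $K$ on functions $\Phi$ of mean zero on $\mathbb P^1(F_v)$. The group $\sn(\oo)$ has an orbit on $\mathbb P^1(F_v)$ whose complement $O$ has measure $1/(q+1)$. Therefore
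\[\|P\Phi\|^2\le\frac{q+1}q\left|\int_O\Phi\right|^2+\int_O|\Phi|^2\le\frac{q+1}q\int_O|\Phi|^2.\]
Averaging over the $K$-translates of $\Phi$ gives the bound $\|\Phi\|^2/q$, as required.

For (iv), choose a real-valued $\phi\in C_c^\infty(F_v^\times)$ with $\bigl||y|^{\sigma-1}-\phi(y)\bigr|\le\e(1+|y|^{-3/4})$. As $R(\frac14)$ is bounded, it suffices to prove the compactness of the self-adjoint operator obtained by replacing $|y|^{s-1}$ with $\phi(y)$. By Fourier inversion, this operator is $\pi_v(\nu)$, where $\nu$ is the pushforward of $\hat\phi(x)\,dx\,dk$ under $(x,k)\mapsto k^{-1}\sn(x)k$. The finite measure $\nu$ is absolutely continuous on the surface of nontrivial unipotent elements. Multiplication of two unipotent elements is a dominant map to $\SL_2$, and so is a submersion almost everywhere. Hence $\nu*\nu\in L^1(\SL_2(F_v))$. By admissibility, $\pi_v(\nu)^2$ is compact, and therefore so is $\pi_v(\nu)$.
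\end{proof}

\subsection{Local Unfolding}

\begin{proof}[Proof of Lemma \ref{lem:unfold}]
Inserting the definition of $\Xi_s$, we see that the integral is
\[\int_K\int_{G(F_v)}H(g)^s\langle gW,kW\rangle\ol{\langle gW',kW'\rangle}\,dg\,dk.\]
Write $g=\sn(x)\sa(y)k'$, so that $dg$ is proportional to $|y|^{-1}\,dx\,d^\times y\,dk'$. By Parseval's identity, the integral over $x$ is a constant multiple of
\[\int_{F_v^\times}(W\ol{W'})(\sa(ty)k')\,(W'\ol W)(\sa(t)k)\,\frac{d^\times t}{|t|}.\]
The constant is the ratio of $d^\times t$ to $dt/|t|$, which is $\zeta_v(1)$ for $v\notin S_0$. The substitution $y\mapsto y/t$ separates the variables and gives the identity. For $W=W'$ and real $s$, these steps are justified by positivity. Absolute convergence in general then follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{An Archimedean Test Vector}

\begin{proof}[Proof of Lemma \ref{lem:test}]
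Write $\pi_v=\chi_1\boxplus\chi_2$ with $|\chi_2|=|\cdot|^{\vartheta/2}$, and put $\nu \coloneqq \chi_1/\chi_2$. Then $\nu$ is either unitary or equal to $|\cdot|^{-\vartheta}$, and its analytic conductor is $\asymp Q$. Let $\|\cdot\|$ be the Euclidean absolute value on $F_v$. Fix $\phi\in C_c^\infty(F_v)$ that equals $1$ for $\|x\|\le2$ and vanishes for $\|x\|\ge3$.

Let $\bar\sn(x)$ be the transpose of $\sn(x)$, and consider the vector in the induced model whose value at $\bar\sn(x)$ is $\phi(x)$. The Jacquet integral attaches to it a Whittaker function $W$ with
\[W(\sa(y)\bar\sn(u))=\chi_2(y)|y|^{1/2}G_u(y),\qquad G_u(y) \coloneqq \int_{F_v}\phi\left(u+\frac1x\right)\nu^{-1}(x)\psi(-xy)\frac{dx}{|x|},\]
where the integral is understood as a Fourier transform. The function $\phi(1/x)\nu^{-1}(x)/|x|$ has bounded $L^2$-norm, and when $\vartheta>0$ so do its first derivatives. By Plancherel's theorem, $\|W\|^2\asymp\int|y|^\vartheta|G_0(y)|^2\,dy\ll1$. We take $W_0 \coloneqq W/\|W\|$.

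For $\|u\|\le1$, we have that $H(\bar\sn(u))\asymp1$ and that $du$ is comparable to the $K$-invariant measure on $\mathbb P^1(F_v)$. It therefore suffices to find $t$ with $|t|\asymp1$ such that
\begin{equation}\label{eqn:G}
|G_u(y)|+|G_u(ty)|\gg Q^{-1/2}|y|^{-\vartheta}\qquad\text{for $\|u\|\le1$ and $|y|\le c_0Q$}.
\end{equation}
Indeed, the measure in the lemma is then $\gg\int_{xQ/2\le|y|\le xQ}Q^{-1}|y|^{1-\vartheta}\,d^\times y\asymp x^{1-\vartheta}$, since $Q\asymp1$ when $\vartheta>0$.

Write $\phi(u+1/x)=1-\beta_u(x)$. The functions $\beta_u$ lie in a bounded subset of $C_c^\infty(F_v)$ and equal $1$ for $\|x\|\le\frac14$. For $\nu\ne1$, Tate's local functional equation gives
\[G_u(y)=\Gamma(\nu)\nu(y)-Z_u(y),\qquad Z_u(y) \coloneqq \int_{F_v}\beta_u(x)\nu^{-1}(x)\psi(-xy)\frac{dx}{|x|}.\]
Here $Z_u$ is defined by analytic continuation, and $|\Gamma(\nu)|\asymp|L(0,\nu^{-1})/L(1,\nu)|$.

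Suppose that $Q$ is large, so that $\nu$ is unitary and $|\Gamma(\nu)|\asymp Q^{-1/2}$. The generator $\partial$ of either the dilations or the rotations of $F_v$ satisfies $\partial\nu=i\lambda\nu$ with $\lambda$ real and $\|\lambda\|\asymp Q^{1/[F_v:\R]}$. For $|y|\le c_0Q$, the $\partial$-derivative of the phase in $Z_u(y)$ has size $\asymp\|\lambda\|$, and its higher derivatives are $O(\|\lambda x\|)$. Two integrations by parts leave an amplitude that is $O(\|x\|\|\lambda\|^{-2})$. Hence $Z_u(y)\ll Q^{-1}$, which proves \eqref{eqn:G}.

If instead $Q$ is bounded, then $\nu$ lies in a compact set, and
\[G_u(y)-G_u(ty)=\Gamma(\nu)(1-\nu(t))\nu(y)+O_t(\|y\|).\]
This extends to $\nu=1$ by continuity. On this compact set, $\Gamma$ has no zeros, and its only pole is a simple pole at $\nu=1$. For each $\nu$, the coefficient $\Gamma(\nu)(1-\nu(t))$ is therefore nonzero for some $t$. By compactness, it is $\gg1$ for some $t$ in a fixed finite set. This proves \eqref{eqn:G} once $c_0$ is sufficiently small.
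\end{proof}

\begin{thebibliography}{BCGNT}

\bibitem[Ban97]{Ban97} W. D. Banks, \emph{Twisted symmetric-square $L$-functions and the nonexistence of Siegel zeros on $\GL(3)$}, Duke Math. J. 87 (1997).

\bibitem[BB11]{BB11} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. 174 (2011).

\bibitem[BCGNT]{BCGNT} G. Boxer, F. Calegari, T. Gee, J. Newton, and J. A. Thorne, \emph{The Ramanujan and Sato--Tate conjectures for Bianchi modular forms}, arXiv:2309.15880.

\bibitem[Clo13]{Clo13} L. Clozel, \emph{Purity reigns supreme}, Int. Math. Res. Not. (2013).

\bibitem[GJ78]{GJ78} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978).

\bibitem[HB09]{HB09} D. R. Heath-Brown, \emph{Convexity bounds for $L$-functions}, Acta Arith. 136 (2009).

\bibitem[HR95]{HR95} J. Hoffstein and D. Ramakrishnan, \emph{Siegel zeros and cusp forms}, Int. Math. Res. Not. (1995).

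\bibitem[Hol10]{Hol10} R. Holowinsky, \emph{Sieving for mass equidistribution}, Ann. of Math. 172 (2010).

\bibitem[HS10]{HS10} R. Holowinsky and K. Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. 172 (2010).

\bibitem[Hu18]{Hu18} Y. Hu, \emph{Triple product formula and mass equidistribution on modular curves of level $N$}, Int. Math. Res. Not. (2018).

\bibitem[Hua26]{Hua26} B. Huang, \emph{Effective quantum unique ergodicity on the modular surface}, arXiv:2612.22318.

\bibitem[Ich08]{Ich08} A. Ichino, \emph{Trilinear forms and the central values of triple product $L$-functions}, Duke Math. J. 145 (2008).

\bibitem[Jac72]{Jac72} H. Jacquet, \emph{Automorphic Forms on $\GL(2)$, Part II}, Lecture Notes in Math. 278, Springer, 1972.

\bibitem[Kim03]{Kim03} H. H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. 16 (2003).

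\bibitem[KS02]{KS02} H. H. Kim and F. Shahidi, \emph{Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$}, Ann. of Math. 155 (2002).

\bibitem[KMV02]{KMV02} E. Kowalski, P. Michel, and J. VanderKam, \emph{Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J. 114 (2002).

\bibitem[LOT19]{LOT19} R. J. Lemke Oliver and J. Thorner, \emph{Effective log-free zero density estimates for automorphic $L$-functions and the Sato--Tate conjecture}, Int. Math. Res. Not. (2019); arXiv:1505.03122.

\bibitem[Lin06]{Lin06} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).

\bibitem[Lok01]{Lok01} H. Y. Loke, \emph{Trilinear forms of $\mathfrak{gl}_2$}, Pacific J. Math. 197 (2001).

\bibitem[Mar11]{Mar11} S. Marshall, \emph{Mass equidistribution for automorphic forms of cohomological type on $\GL_2$}, J. Amer. Math. Soc. 24 (2011).

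\bibitem[MV10]{MV10} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $\GL_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Nel11]{Nel11} P. D. Nelson, \emph{Equidistribution of cusp forms in the level aspect}, Duke Math. J. 160 (2011).

\bibitem[Nel12]{Nel12} P. D. Nelson, \emph{Mass equidistribution of Hilbert modular eigenforms}, Ramanujan J. 27 (2012).

\bibitem[Nel25]{Nel25} P. D. Nelson, \emph{Soft bounds for local triple products and the subconvexity-QUE implication for $\GL_2$}, arXiv:2505.13256.

\bibitem[NPS14]{NPS14} P. D. Nelson, A. Pitale, and A. Saha, \emph{Bounds for Rankin--Selberg integrals and quantum unique ergodicity for powerful levels}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Pra90]{Pra90} D. Prasad, \emph{Trilinear forms for representations of $\GL(2)$ and local $\epsilon$-factors}, Compositio Math. 75 (1990).

\bibitem[Ram00]{Ram00} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\SL(2)$}, Ann. of Math. 152 (2000).

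\bibitem[RS94]{RS94} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

\bibitem[Sou10a]{Sou10a} K. Soundararajan, \emph{Quantum unique ergodicity for $\SL_2(\Z)\backslash\mathbb H$}, Ann. of Math. 172 (2010).

\bibitem[Sou10b]{Sou10b} K. Soundararajan, \emph{Weak subconvexity for central values of $L$-functions}, Ann. of Math. 172 (2010).

\bibitem[ST19]{ST19} K. Soundararajan and J. Thorner, \emph{Weak subconvexity without a Ramanujan hypothesis}, Duke Math. J. 168 (2019).

\bibitem[Tho26]{Tho26} J. Thorner, \emph{Effective quantum unique ergodicity for $\mathrm{PSL}_2(\Z)\backslash\mathbb H$}, preprint (2026).

\bibitem[Wat08]{Wat08} T. C. Watson, \emph{Rankin triple products and quantum chaos}, arXiv:0810.0425.

\bibitem[Zen26]{Zen26} P. Zenz, \emph{Effective quantum unique ergodicity for Hecke--Maass cusp forms}, arXiv:2612.24668.

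\end{thebibliography}

\end{document}
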